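# The local Langlands correspondence and the formal degree conjecture for depth-zero discrete series

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an unramified reductive group with anisotropic centre over any non-archimedean local field. We construct a canonical bijection between the depth-zero discrete series of the pure inner forms of $G$ and the enhanced tame discrete $L$-parameters. We prove the Hiraga–Ichino–Ikeda formula for the formal degrees of all these representations. Starting from Zhu's tame categorical equivalence, we compute the Euler pairing of coherent sheaves on the stack of parameters, and we express the adjoint $\gamma$-factor through intersection numbers over a Slodowy slice. No case analysis is used. For odd $p\nmid|W|$, the bijection and the formula extend to discrete series of any depth whose twisted Levi subgroup splits over an unramified extension.

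## 1. Introduction

### 1.1. Results

Let $F$ be a non-archimedean local field of any characteristic, with residue field $\mathbb F_q$ of characteristic $p$. Let $G$ be an unramified connected reductive $F$-group with anisotropic centre, for example any unramified semisimple group. Write $W$ for its absolute Weyl group and $\sigma$ for Frobenius.

The pure inner forms $G_b$ are indexed by $b\in H^1(F,G)=\operatorname{Irr}Z(\hat G)^\sigma$. For adjoint $G$ these are all the inner forms. A parameter $\varphi:W_F\times \mathrm{SL}_2(\mathbb C)\to{}^LG$ is *tame* if it is trivial on wild inertia. It is *discrete* if $S_\varphi=Z_{\hat G}(\varphi)$ is finite.

Fix an additive character $\psi$ of order zero. We use the Haar measure of [HII], for which
$$\operatorname{vol}G_b(F)_{x,0+}=q^{-(\dim G+\dim\mathbb G_x)/2}.\tag{1.1}$$
Here $\mathbb G_x$ is the reductive quotient at the point $x$ of the building; see [Gr]. We write $d(\pi)$ for the formal degree of a discrete series $\pi$.

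**Theorem A.** *There is a bijection $\pi\mapsto(\varphi_\pi,\rho_\pi)$,*
$$\coprod_{b\in H^1(F,G)}\{\text{depth-zero discrete series of }G_b(F)\}\longrightarrow\{(\varphi,\rho):\varphi\text{ tame discrete},\ \rho\in\operatorname{Irr}S_\varphi\}/\hat G,$$
*such that $Z(\hat G)^\sigma$ acts on $\rho_\pi$ through $b$, and*
$$d(\pi)=\frac{\dim\rho_\pi}{|S_{\varphi_\pi}|}\,\bigl|\gamma(0,\operatorname{Ad}\circ\varphi_\pi,\psi)\bigr|.\tag{1.2}$$
*It is characterised as follows. Let $\mathfrak A_\pi$ be the coherent complex attached to $\pi$ by Zhu's equivalence. Then $\varphi_\pi$ is the unique discrete parameter in the support of $\mathfrak A_\pi$. The fibre of $\mathfrak A_\pi$ there has class $\pm\rho_\pi$ in the representation ring $R(S_{\varphi_\pi})$.*

The bijection therefore involves no choices beyond those that normalise the equivalence.

For odd $p\nmid|W|$, Dat and Fintzen [DF] attach to each irreducible representation a twisted Levi subgroup, the smallest group in a Yu sequence. We call the representation *of unramified type* if this subgroup splits over an unramified extension.

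**Theorem B.** *Suppose that $p$ is odd and $p\nmid|W|$. The discrete series of unramified type of the groups $G_b(F)$, of arbitrary depth, are in bijection with the classes of pairs $(\varphi,\rho)$ such that $\varphi$ is discrete, $\varphi(I_F)$ lies in a torus of $\hat G$, and $\rho\in\operatorname{Irr}S_\varphi$. The bijection respects $b$ and satisfies (1.2).*

This second bijection depends on choices of $L$-embeddings and of the equivalences in [DF].

### 1.2. Earlier results

Formula (1.2) is the conjecture of Hiraga, Ichino and Ikeda [HII]. The best previous results are as follows.

- **Unipotent representations.** These were classified by Lusztig [Lu]. Formula (1.2) is due to Reeder, Opdam and Feng–Opdam–Solleveld, by arguments that rest on case-by-case computations [Re, FOS].
- **Regular and non-singular supercuspidals.** These were parametrised in [DR, Ka], with (1.2) proved in [HII, Sc, Oh]. Solleveld–Xu [SX] and Mishra [Mi2] parametrise blocks with non-singular supercuspidal support. Ricci [Ri] proves (1.2) for principal series of quasi-split groups.
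- **General supercuspidals.** For simple adjoint groups, Fujii [Fj] constructs a surjection from cuspidal enhanced parameters onto the depth-zero supercuspidals. He proves that it is bijective for certain types, and proves (1.2) when it is bijective. Mishra [Mi1] constructs a correspondence for tame supercuspidals over $p$-adic fields with $p$ large. Both constructions involve choices.
- **Particular groups.** Formula (1.2) is known in all depths for $p$-adic classical groups and for $G_2$; see [BP, Tk] and the references there.
- **The categorical correspondence.** Zhu [Z] proves the equivalence recalled in §2.2 and uses it to attach parameters to depth-zero representations. Bertoloni Meli and Koshikawa [BK] study cuspidal sheaves on its spectral side.

Theorem A treats all depth-zero discrete series, with no condition on their supercuspidal support or on $p$. To my knowledge, neither the classification nor (1.2) was known in this generality. For example, both were open in types $F_4,E_6,E_7,E_8$ for the non-supercuspidal discrete series whose support is neither unipotent nor non-singular. The proof uses neither the classification of unipotent representations nor Lusztig's Jordan decomposition.

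### 1.3. Dependencies and limits

Theorem A relies on the preprint [Z], and through it on the monodromic form of Bezrukavnikov's equivalence [Be]. Theorem B also relies on [DF]. The statements used are given in §2.2 and §7.

I do not prove stability or the endoscopic character identities. I do not identify the generic or the supercuspidal members of a packet, and I do not compare the labels $\rho_\pi$ with those of the explicit constructions above.

### 1.4. Method

Discrete series can be recognised as the vectors of norm one and positive formal degree in the Euler–Poincaré lattice. Near a discrete parameter $\varphi$, we identify this lattice isometrically with $R(S_\varphi)$ (§4). The formal degree is represented by a $K$-theory class that is an eigenvector for the Hecke operators (§3). Its fibre at $\varphi$ is therefore a multiple of the regular representation. An identity in symplectic geometry shows that the dimension of this fibre is the adjoint $\gamma$-factor (§5).

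Several of these ideas have antecedents. Euler–Poincaré methods for formal degrees come from [SS, Re]. The use of norm-one vectors, and the expected link with Springer theory, come from Ciubotaru–Opdam [CO1, CO2]. The Hecke eigenvector property is suggested by [HKW]. The local model in §4 is the one that links the stack of parameters with Vogan varieties [BCHN].

## 2. Two inputs

### 2.1. Harmonic analysis

Let $J$ be a connected reductive $F$-group with anisotropic centre. Finitely generated smooth representations of $J(F)$ have finite resolutions by finitely generated projectives. For $\pi,\pi'$ of finite length put
$$\mathrm{EP}(\pi,\pi')=\sum_i(-1)^i\dim\operatorname{Ext}^i(\pi,\pi').$$
We use the following facts [SS, Me, OS].

- The form $\mathrm{EP}$ is symmetric and positive semidefinite.
- It vanishes if one argument is induced from a proper parabolic subgroup.
- If $\pi$ is a discrete series and $\pi'$ is irreducible and tempered, it equals $1$ when $\pi\simeq\pi'$ and $0$ otherwise.

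Let $\Lambda(J)$ be the Grothendieck group of finite-length representations modulo the radical of $\mathrm{EP}$.

Suppose a projective $P$ is given by an idempotent matrix $(e_{ij})$ over $C_c^\infty(J(F))$. Put $\operatorname{rk}P=\sum e_{ii}(1)$. Writing $\operatorname{ind}$ for compact induction, we have $\operatorname{rk}\operatorname{ind}_K\tau=\dim\tau/\operatorname{vol}K$ for compact open $K$. Extend $\operatorname{rk}$ to finitely generated representations by resolutions.

**Lemma 2.1.** *The function $\operatorname{rk}$ descends to $\Lambda(J)$. The map $\pi\mapsto[\pi]$ is a bijection from the discrete series onto*
$$\{v\in\Lambda(J):\mathrm{EP}(v,v)=1,\ \operatorname{rk}v>0\},$$
*and $d(\pi)=\operatorname{rk}\pi$.*

*Proof.* The Plancherel formula gives $\operatorname{rk}P=\int\dim\operatorname{Hom}(P,\pi')\,d\mu(\pi')$. Almost every $\pi'$ outside the discrete series is properly induced. Hence, for $\pi$ of finite length,
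$$\operatorname{rk}\pi=\sum_{\pi'\text{ discrete}}d(\pi')\,\mathrm{EP}(\pi,\pi').$$
This proves the first and last assertions.

By the Langlands classification, $\Lambda(J)$ is generated by irreducible tempered representations. It is thus the orthogonal sum of a lattice having the discrete series as orthonormal basis, and a positive definite integral lattice on which $\operatorname{rk}=0$. A vector of norm one lies in one of the two summands. ∎

### 2.2. Zhu's equivalence

Fix a pinning of $G$, a prime $\ell\ne p$, and an isomorphism $\overline{\mathbb Q}_\ell\simeq\mathbb C$. Let $X=X^*(\hat T)$, let $r$ be its rank, and let $\nu$ be the number of positive roots.

Let $\widetilde W=X\rtimes W$, and let $\Omega\subset\widetilde W$ be the stabiliser of the base alcove in $\mathcal A=X\otimes\mathbb R$. The basic elements of the Kottwitz set $B(G)$ form the set $H^1(F,G)$. They correspond to the $\Omega$-conjugacy classes in $\Omega\sigma$.

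If $b$ corresponds to $u\sigma$, the $u\sigma$-stable faces $\mathfrak f$ of the base alcove index the standard parahoric subgroups $P_{\mathfrak f}\subset G_b(F)$. Write $P_{\mathfrak f}^+$ for the pro-$p$ radical, $\mathbb G_{\mathfrak f}$ for the reductive quotient, and $W_{\mathfrak f}$ for its Weyl group.

Put $\mathcal G=\hat G/\hat G$ and $\mathcal B=\hat B/\hat B$ (adjoint quotient stacks), and let $[q]$ be the $q$-th power map. The stack of tame parameters is
$$\mathrm{Loc}=\{(f,\tau)\in\hat G\sigma\times\hat G: f\tau f^{-1}=\tau^q\}/\hat G.$$
It is the fibre product, classical or derived, of the diagonal and $([q],\sigma):\mathcal G\to\mathcal G\times\mathcal G$.

For $w\in W$ let $\mathrm{St}_w\subset\mathcal B\times_{\mathcal G}\mathcal B$ be the reduced closure of the locus where the two Borel subgroups have relative position $w$. We normalise $w$ so that the two images $t_1,t_2\in\hat T$ of $\tau$ satisfy $t_1=w(t_2)$.

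Let $Y_w$ be the derived fibre product of $\mathrm{St}_w\to\mathcal B\times\mathcal B$ and $([q],\sigma):\mathcal B\to\mathcal B\times\mathcal B$. It has a proper map $p_w:Y_w\to\mathrm{Loc}$, a dualizing complex $\omega_{Y_w}$, and line bundles $\mathcal O(\mu)$ for $\mu\in X$.

Let $\mathcal C$ be the category of compact tame sheaves on the stack of $G$-isocrystals. For $b\in B(G)$ let $\mathcal C_b$ be the bounded derived category of finitely generated depth-zero representations of $G_b(F)$. If $b$ is not basic, the centre of $G_b$ contains a nontrivial split torus. We use the following from [Z, Theorem 1.2 and §§4–5].

**(Z1)** There are adjoint pairs $(i_{b!},i_b^!)$ and $(i_b^*,i_{b*})$ between $\mathcal C_b$ and $\mathcal C$. The functors $i_{b!}$ and $i_{b*}$ are fully faithful, and they coincide for basic $b$. One has $i_b^!i_{b'*}=0$ for $b\neq b'$. Every $M\in\mathcal C$ is a finite successive extension of the $i_{b*}i_b^!M$, and also of the $i_{b!}i_b^*M$.

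**(Z2)** There is an equivalence $\mathcal C\simeq D^b\mathrm{Coh}(\mathrm{Loc})$, by which we identify the two categories. For basic $b$, the group $Z(\hat G)^\sigma$ acts on $i_{b*}\mathcal C_b$ through $b$. (This fixes our sign convention for the Kottwitz isomorphism.) We put $\mathfrak A_\pi=i_{b*}\pi$.

**(Z3)** There are affine Deligne–Lusztig classes $D(c)\in K_0(\mathcal C)$, for $c\in\widetilde W\sigma$, with the following properties.

- **(a)** $D(c)$ depends only on the $\widetilde W$-conjugacy class of $c$.
- **(b)** For $b,u,\mathfrak f$ as above and $w\in W_{\mathfrak f}$,
$$D(wu\sigma)=(-1)^{\ell(w)}\sum_{\theta\in\operatorname{Irr}\mathbb T_w(\mathbb F_q)}\bigl[i_{b*}\operatorname{ind}_{P_{\mathfrak f}}R_{\mathbb T_w}^{\mathbb G_{\mathfrak f}}(\theta)\bigr].$$
- **(c)** For $\mu\in X$ and $w\in W$, we have $D(t_\mu w\sigma)=\varepsilon\,[p_{w*}(\omega_{Y_w}\otimes\mathcal O(\mu))]$. Here $\varepsilon$ is one fixed sign, depending only on shift conventions.

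Statement (Z3) is the construction of the equivalence, read in Grothendieck groups. Here is the translation. The equivalence is the Frobenius trace of a monoidal equivalence between the monodromic affine Hecke category and ind-coherent sheaves on a completion of $\mathcal B\times_{\mathcal G}\mathcal B$. The monoidal equivalence sends the cofree costandard object $\nabla_w$, for $w\in W$, to $\omega_{\mathrm{St}_w}$. It sends the Wakimoto object $J_\mu$ to $\omega_{\mathrm{St}_1}\otimes\mathcal O(\mu)$.

Let $\mathrm{Ch}$ be the trace functor, and put $D(v\sigma)=[\mathrm{Ch}\,\nabla_v]$ for $v\in\widetilde W$. For a simple affine reflection, the cone of the map from the standard to the costandard object is a shifted cone of an endomorphism of the unit. So in the Grothendieck ring of the triangulated category generated by the $\nabla_v$, the map $v\mapsto[\nabla_v]$ is multiplicative and $[J_\mu]=[\nabla_{t_\mu}]$.

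Now (a) is the trace property of $\mathrm{Ch}$, and (c) follows from the two matchings above. In (b), Lang's theorem identifies $\mathrm{Ch}\,\nabla_{wu}$ with the compact induction of the cohomology of a Deligne–Lusztig variety, shifted by $\ell(w)$.

## 3. The formal degree as a class in $K$-theory

The closed points $\lambda$ of the coarse space of $\mathrm{Loc}$ are the classes of pairs $(f,s)$ with both entries semisimple. Let $\mathcal C^\lambda\subset\mathcal C$ consist of the complexes supported on the fibre over $\lambda$. These subcategories are mutually orthogonal. Put $K_\lambda=K_0(\mathcal C^\lambda)$.

**Lemma 3.1.**

1. *For $M\in\mathcal C$ and $M'\in\mathcal C^\lambda$, the space $\operatorname{Ext}^*(M,M')$ is finite-dimensional. So the Euler characteristic $\chi(M,M')$ is defined.*
2. *For $M\in\mathcal C^\lambda$, each $i_b^!M$ has cohomology of finite length. In $K_0(\mathcal C)$ we have $[M]=\sum_{b\text{ basic}}[i_{b*}i_b^!M]$.*
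3. *Let $\Lambda_\lambda$ be $K_\lambda$ modulo the radical of $\chi$. Then $M\mapsto(i_b^!M)_b$ is an isometry from $\bigoplus_\lambda\Lambda_\lambda$ onto the depth-zero summand of $\bigoplus_{b\text{ basic}}\Lambda(G_b)$.*

*Proof.* (1) Each $\operatorname{Ext}^n(M,M')$ is a finitely generated $\mathcal O(\mathrm{Loc})$-module supported at $\lambda$, so it is finite-dimensional. Filtering $M$ by the $i_{b!}i_b^*M$ shows that only finitely many are nonzero.

(2) Apply (1) with first argument $i_{b!}P$, for $P$ projective. This shows that the finitely generated cohomology of $i_b^!M$ is admissible, hence of finite length.

Let $b$ be non-basic and let $\pi$ have finite length. Choose a smooth surjection $G_b(F)\to\mathbb Z$ that is nonzero on the centre. Then $\pi\otimes\mathbb C[\mathbb Z]$ is finitely generated, and $\pi$ is the cokernel of an injective endomorphism of it. So $[\pi]=0$ in $K_0(\mathcal C_b)$. Now use (Z1).

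(3) By (2) and adjunction,
$$\chi(M,M')=\sum_{b\text{ basic}}\mathrm{EP}(i_b^!M,i_b^!M').$$
If $\pi$ is irreducible, then $\operatorname{End}(i_{b*}\pi)=\mathbb C$, so $i_{b*}\pi$ lies in a single $\mathcal C^\lambda$. This gives surjectivity. ∎

We transport $\operatorname{rk}$ to the $\Lambda_\lambda$ by summing over basic $b$. Define
$$\delta=\sum_{b\text{ basic}}\ \sum_{\mathfrak f}\frac{(-1)^{\dim\mathfrak f}}{\operatorname{vol}\operatorname{Stab}(\mathfrak f)}\,\bigl[i_{b*}\operatorname{ind}_{P_{\mathfrak f}^+}1\bigr]\in K_0(\mathcal C)\otimes\mathbb Q.$$
Here $\mathfrak f$ runs over the $G_b(F)$-orbits of facets of the building of $G_b$ over $F$. Call $w\sigma$ *elliptic* if it fixes no nonzero element of $X$.

**Proposition 3.2.**

1. *$\chi(\delta,M)=\operatorname{rk}M$ for $M\in K_\lambda$.*
2. *We have*
$$\delta=\frac{q^\nu}{|W|}\sum_{w\sigma\text{ elliptic}}\ \frac1{\det(1-q^{-1}w\sigma)}\sum_{\mu\in X/(1-w\sigma)X}D(t_\mu w\sigma).$$
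3. *For every finite-dimensional algebraic representation $U$ of $\hat G$, we have $U\otimes\delta=(\dim U)\,\delta$. Hence $\operatorname{rk}(U\otimes M)=\dim U\cdot\operatorname{rk}M$.*

*Proof.* (1) A depth-zero representation $\pi$ is resolved by the oriented chain complex of the building with coefficients $\pi^{P_{\mathfrak f}^+}$ [SS, MS]. Take ranks.

(2) By [DL, §7], the regular character of $\mathbb G_{\mathfrak f}(\mathbb F_q)$ is
$$\frac{1}{|W_{\mathfrak f}|}\sum_{w\in W_{\mathfrak f}}(-1)^{\ell(w)}\frac{|\mathbb G_{\mathfrak f}(\mathbb F_q)|_{p'}}{|\mathbb T_w(\mathbb F_q)|}\sum_\theta R_{\mathbb T_w}(\theta).$$
By (1.1), $|\mathbb G_{\mathfrak f}(\mathbb F_q)|_{p'}/\operatorname{vol}P_{\mathfrak f}=q^{\nu+r}$. Also $|\mathbb T_w(\mathbb F_q)|=q^r\det(1-q^{-1}\bar c)$, where $\bar c$ is the linear part of $c=wu\sigma$.

Put $h(c)=D(c)/\det(1-q^{-1}\bar c)$. This is a class function by (Z3a). The orbits of facets of the building of $G_b$ are the $\Omega^\sigma$-orbits of $u\sigma$-stable faces of the base alcove. The quotient $\operatorname{Stab}(\mathfrak f)/P_{\mathfrak f}$ is the stabiliser $\Omega^\sigma_{\mathfrak f}$. So (Z3b) gives
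$$q^{-\nu}\delta=\sum_{(u\sigma,\mathfrak f)\bmod\Omega}\frac{(-1)^{\dim\mathfrak f^{u\sigma}}}{|\Omega^\sigma_{\mathfrak f}|\,|W_{\mathfrak f}|}\sum_{w\in W_{\mathfrak f}}h(wu\sigma)=\sum_{(c,\mathfrak f)\bmod\widetilde W}\frac{(-1)^{\dim\mathfrak f^c}\,h(c)}{|\operatorname{Stab}_{\widetilde W}(c,\mathfrak f)|}.$$
The last sum is over $c\in\widetilde W\sigma$ and $c$-stable facets $\mathfrak f$ of $\mathcal A$. To see the second equality, note that $\mathfrak f$ is a face of exactly $|W_{\mathfrak f}|$ alcoves. Each of them is stabilised by a unique element of $W_{\mathfrak f}\,c$.

Now fix $c$. The cells $\mathfrak f^c$ decompose the fixed space $\mathcal A^c$, so the coefficient of $h(c)$ is the orbifold Euler characteristic of $\mathcal A^c/Z_{\widetilde W}(c)$. If $\bar c$ is not elliptic, this orbifold is empty or finitely covered by a torus of positive dimension, and the coefficient is $0$. If $\bar c$ is elliptic, the coefficient is $|Z_{\widetilde W}(c)|^{-1}$.

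For elliptic $w\sigma$, the group $X$ acts freely by conjugation on $Xw\sigma$, with orbit set $X/(1-w\sigma)X$. This gives (2).

(3) The pullback of $U$ to $Y_w$ is filtered by the line bundles attached to its weights. By (Z3c) and the projection formula, $U\otimes D(t_\mu w\sigma)$ is the sum of the $D(t_{\mu+\mu'}w\sigma)$ over the weights $\mu'$ of $U$, with multiplicity. The inner sum in (2) is invariant under translation of $\mu$. ∎

## 4. The Euler pairing on the stack of parameters

A discrete parameter $\varphi$ defines an open substack $BS_\varphi\subset\mathrm{Loc}$, as we recall below. Restriction gives a map $\operatorname{res}_\varphi:K_0(\mathcal C)\to R(S_\varphi)$. Let $\langle\,,\rangle$ be the usual inner product of characters.

**Theorem 4.1.**

1. *If no discrete parameter lies over $\lambda$, then $\operatorname{rk}$ vanishes on $\Lambda_\lambda$.*
2. *If a discrete parameter $\varphi$ lies over $\lambda$, it is the only one, and $\operatorname{res}_\varphi$ induces an isometry $\Lambda_\lambda\xrightarrow{\sim}R(S_\varphi)$. Moreover $\operatorname{rk}v=\langle\operatorname{res}_\varphi\delta,\operatorname{res}_\varphi v\rangle$ for $v\in\Lambda_\lambda$.*

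### 4.1. The local model

Let $\lambda=(f,s)$. The element $s$ has finite order prime to $p$. Put
$$H=Z_{\hat G}(s),\qquad Z=Z_H(f),\qquad V=\{N\in\mathfrak h:\operatorname{Ad}(f)N=qN\}.$$
The reductive group $Z$ has finitely many orbits on $V$. They correspond to the $L$-parameters over $\lambda$ through $N\mapsto(f,se^N)$. Define
$$\mathcal L=\{(x,N)\in\mathfrak z\times V:[x,N]=0\}/Z,$$
and let $\mathcal L_0\subset\mathcal L$ be the locus where $x$ is nilpotent.

The map $(x,N)\mapsto(e^xf,se^N)$ identifies the completion of $\mathcal L$ along $\mathcal L_0$ with the completion of $\mathrm{Loc}$ along the fibre over $\lambda$. Indeed, in Weil–Deligne coordinates the relevant open and closed part of $\mathrm{Loc}$ is
$$\{(f',N)\in Hf\times\mathfrak h:\operatorname{Ad}(f')N=qN\}/H.$$
After completion, Luna's slice theorem and the exponential replace $Hf/H$ by $\mathfrak z/Z$. There $\operatorname{Ad}(e^xf)-q$ is invertible on the eigenspaces of $f$ other than $V$. On $V$ it is $\operatorname{ad}x$ times an invertible operator.

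Thus $\mathcal C^\lambda$ is the category of bounded coherent complexes on $\mathcal L$ supported on $\mathcal L_0$. In particular $K_\lambda=G_0(\mathcal L_0)$, the Grothendieck group of coherent sheaves.

For $N\in V$, choose an $\mathfrak{sl}_2$-triple $(N,h,N^-)$ in $\mathfrak h$ with $h\in\mathfrak z$ and $\operatorname{Ad}(f)N^-=q^{-1}N^-$. Its centraliser $S_N$ in $Z$ is a Levi factor of the stabiliser $Z_N$. It is also the centraliser of the corresponding $L$-parameter.

**Lemma 4.2.** *There is a semisimple $S_N$-invariant element $\eta_N\in\mathfrak s_N$ that acts on the normal space $V/[\mathfrak z,N]$ with positive real eigenvalues. If $S_N$ is finite, then the orbit of $N$ is open and $Z_N=S_N$.*

*Proof.* The semisimple element $f_N=fq^{-h/2}$ centralises the triple. Let $\eta_N$ be the logarithm of its hyperbolic part. Everything that commutes with a positive power of $f_N$ commutes with $\eta_N$. This applies to $s$, to $f$, to the triple and to $S_N$. So $\eta_N$ is an invariant element of $\mathfrak s_N$.

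The normal space is $V\cap\mathfrak h^{N^-}$. On its part of $h$-weight $-k\le0$, the element $\eta_N$ acts by $(1+k/2)\log q>0$.

If $S_N$ is finite, then $\eta_N=0$, so the normal space vanishes. On the part of $\mathfrak z_N$ of $h$-weight $k\geq0$, the element $\eta_N$ acts by $-(k/2)\log q$. Hence $\mathfrak z_N=\mathfrak s_N=0$. ∎

So at most one discrete parameter $\varphi$ lies over $\lambda$, namely the one given by the open orbit. In that case $\dim V=\dim Z$, and the part of $\mathcal L$ over the open orbit is $BS_\varphi$.

### 4.2. Classes that deform

For a nonzero semisimple $\eta\in\mathfrak z$, put
$$\mathcal L^\eta=\mathcal L\times_{\mathfrak z/\!/Z}\mathbb A^1,$$
where $t\in\mathbb A^1$ maps to the class of $t\eta$. This stack is finite over $\mathcal L$. Its fibre at $t=0$ is $\mathcal L_0$, up to nilpotents.

For a locally closed $Z$-stable subset $V'\subset V$, a subscript $V'$ denotes the part over $V'$. Taking the cone of multiplication by $t$ defines
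$$\operatorname{sp}_\eta:G_0(\mathcal L^\eta_{V'})\to G_0(\mathcal L_{0,V'}).$$
These maps commute with closed pushforward and open restriction in $V'$.

**Lemma 4.3.**

1. *For $V'=V$, the image of $\operatorname{sp}_\eta$ lies in the radical of $\chi$.*
2. *Every class in $K_\lambda$ supported over the non-open orbits lies in the radical.*

*Proof.* (1) Let $\mathcal F$ be coherent on $\mathcal L^\eta$, viewed on $\mathcal L$, and let $M\in\mathcal C^\lambda$. Each $\operatorname{Ext}^n(\mathcal F,M)$ is finite-dimensional, so the kernel and cokernel of $t$ on it have the same dimension. They contribute with opposite signs to the finite sum $\chi(\operatorname{cone}(t),M)$, which is therefore zero.

(2) Let $O$ be the orbit of $N$, and let $\mathcal N$ be the nilpotent cone of $\mathfrak s_N$. We have $\mathcal L_O=\mathfrak z_N/Z_N$, and its map to $\mathfrak z/\!/Z$ factors through $\mathfrak s_N/S_N$. The map $\mathfrak z_N/Z_N\to\mathfrak s_N/S_N$ is an affine bundle followed by a gerbe for a unipotent group. Pullback therefore gives
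$$G_0(\mathcal N/S_N)\simeq G_0(\mathcal L_{0,O}),\tag{4.1}$$
compatibly with specialisation.

If $O$ is not open, then $\eta_N\neq0$. Any sheaf on $\mathcal N/S_N$ extends as a constant family over $\mathcal N+\mathbb A^1\eta_N$. So $\operatorname{sp}_{\eta_N}$ is surjective over $O$.

Now let $V'$ be a closed union of non-open orbits, with $O$ open in $V'$. Coherent sheaves extend from open substacks. Hence any class over $V'$ differs from a class in the image of $\operatorname{sp}_{\eta_N}$ by a class over $V'\setminus O$. Conclude by (1) and induction. ∎

*Proof of Theorem 4.1(1).* Take $N$ in the open orbit. By assumption $S=S_N$ is infinite. By Lemma 4.3 and (4.1), $\operatorname{rk}$ descends to $G_0(\mathcal N/S)$ and kills the image of every $\operatorname{sp}_\eta$.

Let $B_S$ be a Borel subgroup of $S^\circ$, with nilradical $\mathfrak n$. The group $G_0(\mathcal N/S^\circ)$ is generated by pushforwards of line bundles on $\mathfrak n/B_S$. To see this, induct over nilpotent orbits. The Jacobson–Morozov resolution $\mathfrak s_{\ge2}/Q$ of an orbit closure is an isomorphism over the orbit, and every class on it is a pushforward from $\mathfrak s_{\geq2}/B_S\subset\mathfrak n/B_S$.

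Take $\eta\neq0$ in the Lie algebra of a maximal torus of $B_S$. The line bundles above extend to $(\mathfrak n+\mathbb A^1\eta)/B_S$, which is proper over $\mathfrak s/S$. So $\operatorname{rk}$ kills all pushforwards from $\mathcal N/S^\circ$. In particular it kills $\mathbb C[\pi_0S]\otimes M$ for every $M\in G_0(\mathcal N/S)$. By Proposition 3.2(3), it also kills $(U-\dim U)\otimes M$ for every representation $U$ of $\hat G$.

The elements $\mathbb C[\pi_0S]$ and $U-\dim U$ generate the unit ideal of $R(S)\otimes\mathbb C=\mathcal O(S)^S$. Indeed, the only semisimple element at which all the $U-\dim U$ vanish is $1$, and the character of $\mathbb C[\pi_0S]$ is nonzero there. Hence $\operatorname{rk}=0$. ∎

### 4.3. The discrete case

Suppose now that the open orbit gives a discrete parameter $\varphi$. Write $S=S_\varphi$ and $\operatorname{res}=\operatorname{res}_\varphi$. Let $\mathcal O_V\in\mathcal C^\lambda$ be the structure sheaf of $\{x=0\}=V/Z$.

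**Lemma 4.4.** $\chi(\mathcal O_V,\mathcal O_V)=1$.

*Proof.* Each of the finitely many orbits in $V$ contributes a piece of dimension $\dim Z$ to $\{[x,N]=0\}$. So these equations form a regular sequence on $\mathfrak z\times V$, contained in the ideal generated by the coordinates of $x$. Tate's resolution [Ta, Theorem 4] then computes $\operatorname{Ext}^*(\mathcal O_V,\mathcal O_V)$ as the $Z$-invariant cohomology of
$$\mathcal O(V)\otimes\operatorname{Sym}(V)\otimes\textstyle\bigwedge\mathfrak z .$$
Here $\mathfrak z$ has degree $1$ and the generators of $\operatorname{Sym}(V)$ have degree $2$. The differential is the Koszul differential of the moment map $\mathbf m:T^*V\to\mathfrak z^*$.

The fibre $\mathbf m^{-1}(0)$ is the union of the conormal bundles of the orbits. Its codimension is $\dim V=\dim\mathfrak z$, so the Koszul complex is a resolution. The cohomology is therefore $\mathcal O(\mathbf m^{-1}(0))^Z$, placed in even degrees. We must show that this space has dimension one.

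Consider the equivariant $\mathcal D$-module $\mathcal M=\mathcal D_V/\mathcal D_V\mathfrak z$. Since the components of $\mathbf m$ form a regular sequence, $\operatorname{gr}\mathcal M=\mathcal O(\mathbf m^{-1}(0))$. As $Z$ is reductive, it suffices to show that $\dim\mathcal M^Z=1$.

On the open orbit, $\mathcal M$ is the structure sheaf, whose invariant sections are the constants. So it suffices to exclude a nonzero invariant section $m$ supported on the other orbits. Choose an orbit $O\ni N$ that is open in the support of $\mathcal D_Vm$.

By Kashiwara's equivalence, near $O$ this module is the direct image of an equivariant local system $\mathcal E$ on $O$. It is thus filtered by the equivariant bundles
$$\mathcal E\otimes\det(T_OV)\otimes\operatorname{Sym}^k(T_OV),\qquad k\ge0,$$
where $T_OV$ is the normal bundle. The element $\eta_N$ acts trivially on the fibre of $\mathcal E$ at $N$. By Lemma 4.2, it acts with positive eigenvalues on the fibre of each of these bundles. None of them has a nonzero invariant section, which is a contradiction. ∎

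*Proof of Theorem 4.1(2).* The map $\operatorname{res}:K_\lambda\to R(S)$ is surjective. By Lemma 4.3 its kernel lies in the radical.

*Step 1: the kernel equals the radical.* Fix $\rho\in\operatorname{Irr}S$ and a basic $b$. Let $P$ be a finitely generated projective generator of the depth-zero representations of $G_b(F)$. The cohomology groups of $\operatorname{Hom}_S((i_{b*}P)|_{BS},\rho)$ are finite-dimensional right $\operatorname{End}(P)$-modules, and almost all of them vanish. They correspond to finite-length representations.

The alternating sum $\Pi_{\rho,b}$ of these representations satisfies
$$\chi(M,\Pi_{\rho,b})=\langle\operatorname{res}i_{b*}M,\rho\rangle$$
for finitely generated projective $M$, and hence for all $M\in\mathcal C_b$. Put $v_\rho=\sum_bi_{b*}\Pi_{\rho,b}$. By Lemma 3.1(2) and the definition of $\delta$,
$$\chi(M,v_\rho)=\langle\operatorname{res}M,\rho\rangle\qquad\text{for }M\in\textstyle\bigoplus_{\lambda'}K_{\lambda'}\text{ and for }M=\delta.\tag{4.2}$$
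It follows that $\operatorname{res}$ kills the radical, and that the class of $v_\rho$ lies in $\Lambda_\lambda$. So $\operatorname{res}:\Lambda_\lambda\to R(S)$ is an isomorphism. It transports $\chi$ to a positive definite integral form $(\,,)$ on $R(S)$.

*Step 2: this form is the standard one.* Restriction $R(Z)=G_0(V/Z)\to R(S)$ is surjective. Tensoring with a representation of $Z$ is adjoint to tensoring with its dual. Hence $(\alpha,\beta)=(\alpha\bar\beta,1)$. In terms of the virtual character $\kappa=\sum_\rho(\rho,1)\bar\rho$, this says
$$(\alpha,\beta)=\frac1{|S|}\sum_{z\in S}\kappa(z)\,\alpha(z)\overline{\beta(z)}.$$
Positive definiteness gives $\kappa(z)>0$ for all $z$. The product $\prod_z\kappa(z)$ is a positive Galois-invariant algebraic integer, so it is at least $1$. The average of $\kappa$ is $(1,1)$, which is $1$ by Lemma 4.4. Equality therefore holds in the inequality of arithmetic and geometric means, and $\kappa=1$.

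Thus $\operatorname{res}$ is an isometry, and (4.2) gives $\operatorname{res}v_\rho=\rho$. Taking $M=\delta$ in (4.2) gives the formula for $\operatorname{rk}$. ∎

## 5. The adjoint $\gamma$-factor and intersection numbers

**Theorem 5.1.** *For every tame discrete $\varphi$, the virtual dimension of $\operatorname{res}_\varphi\delta$ is $\pm|\gamma(0,\operatorname{Ad}\circ\varphi,\psi)|$.*

### 5.1. Reduction to a Slodowy slice

Write $\varphi=(f,se^N)$ as in §4. Let $\Sigma=N+\mathfrak h^{N^-}$ be the Slodowy slice, and write its dimension as $n=r+2m$.

Since $\eta_N=0$ and $\mathfrak s_N=0$, the eigenvalues of $\operatorname{Ad}f$ on $\mathfrak h^{N^-}$ have absolute value at most $1$ and differ from $1$. So $g=q^{-1}\operatorname{Ad}f$ acts on $\Sigma$ with $N$ as its only fixed point, and this fixed point is nondegenerate. Put
$$\widetilde\Sigma=\{(\xi,B):\xi\in\Sigma,\ B\subset\hat G\text{ a Borel subgroup},\ s\in B,\ \xi\in\operatorname{Lie}B\}.$$
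Let $\mathrm{pr}:\widetilde\Sigma\to\Sigma$ and $a:\widetilde\Sigma\to\hat{\mathfrak t}$ be the natural maps.

The Borel subgroups containing $s$ form a disjoint union of flag varieties of $H^\circ$. So $\widetilde\Sigma$ is a disjoint union of copies of the Grothendieck–Springer resolution of $\Sigma$. We use its standard properties [Sl, Gi].

- The map $\mathrm{pr}$ is proper. It is étale of degree $|W|$ over the regular semisimple locus.
- The map $a$ is smooth of relative dimension $2m$ and carries a relative symplectic form $\beta$. Over the regular semisimple locus, $\beta$ is the pullback of the Kirillov–Kostant form. We define the latter using a $\hat G\rtimes\langle\sigma\rangle$-invariant form on $\hat{\mathfrak g}$.
- The fibre product $\widetilde\Sigma\times_\Sigma\widetilde\Sigma$ has pure dimension $n$, and each of its components dominates $\Sigma$.

Let $C_w\subset\widetilde\Sigma\times_\Sigma\widetilde\Sigma$ be the reduced closure of the locus of relative position $w$. Every component of the fibre product lies in exactly one $C_w$. On $C_w$ we have $a(z_1)=w\,a(z_2)$.

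Lift $g$ to $\widetilde\Sigma$ by $g(\xi,B)=(g\xi,fBf^{-1})$. Then
$$a\circ g=q^{-1}\sigma\circ a,\qquad g^*\beta=q^{-1}\beta.\tag{5.1}$$
Let $\Gamma=(1,g):\widetilde\Sigma\to\widetilde\Sigma\times\widetilde\Sigma$. The preimage $\Gamma^{-1}(C_w)$ lies in the projective variety $\mathrm{pr}^{-1}(N)$. So the intersection number $n_w=\deg\Gamma^![C_w]$ is defined.

**Lemma 5.2.** *The virtual dimension of $\operatorname{res}_\varphi D(t_\mu w\sigma)$ is $\varepsilon n_w$.*

*Proof.* Map the completion of $\Sigma$ at $N$ to $\mathcal G$ in two ways, by $j(\xi)=se^\xi$ and $j'(\xi)=s^qe^{q\xi}$. Both maps are formally smooth, by transversality of the slice. Along either, $\mathcal B$ and $\mathrm{St}_w$ pull back to the completions of $\widetilde\Sigma$ and $C_w$.

We have $[q]\circ j=j'$, and conjugation by $f$ gives $\sigma\circ j\simeq j'\circ g$. The derived fixed locus of $g$ on $\Sigma$ is one reduced point, and it maps to $\varphi$. Since fibre products commute with one another, the fibre $Y_{w,\varphi}$ of $p_w$ at $\varphi$ is the derived pullback of $C_w$ along $\Gamma$.

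By (Z3c) and Serre duality, the required dimension is $\varepsilon\chi(Y_{w,\varphi},\mathcal O(-\mu))$. Now $\dim C_w=n$ is the codimension of $\Gamma$. By Riemann–Roch with supports [Fu, Chapter 18], this Euler characteristic is $\deg\Gamma^![C_w]$, whatever the line bundle. ∎

### 5.2. The identity

**Proposition 5.3.**
$$\frac1{|W|}\sum_{w\in W}n_w\,\frac{\det(1-w\sigma)}{\det(1-q^{-1}w\sigma)}=q^{-m}\,\frac{\det(1-\operatorname{Ad}f\mid\mathfrak h^{N^-})}{\det(1-q^{-1}\operatorname{Ad}f\mid\mathfrak h^{N^-})}.$$

*Proof.* Put $\mathcal Y=\widetilde\Sigma\times\widetilde\Sigma$. We use cycle classes in Hodge cohomology with supports [CR, §3.1]. A closed subvariety $C\subset\mathcal Y$ of pure codimension $n$ has a class $\operatorname{cl}(C)\in H^n_C(\mathcal Y,\Omega^n)$. Where $C$ is smooth with equations $e_1,\dots,e_n$, this class is the generalised fraction $de_1\wedge\dots\wedge de_n/(e_1\cdots e_n)$. These classes are compatible with intersection products.

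For a vector bundle $\mathcal E$, an element of $H^n_C(\mathcal Y,\mathcal E)$ is determined by its restriction near the generic points of $C$. This holds because $H^n$ with supports in codimension greater than $n$ vanishes.

For $y\in\mathbb C$, let $\theta_y:\Gamma^*\Omega^n_{\mathcal Y}\to\Omega^n_{\widetilde\Sigma}$ be pullback of forms along the bundle map $v\mapsto(v,\,y\,dg(v))$. Define
$$I_y(C_w)=\int\theta_y\,\Gamma^*\operatorname{cl}(C_w),$$
where $\int$ is the trace map on $H^n_{\mathrm{pr}^{-1}(N)}(\widetilde\Sigma,\Omega^n)$. Then $I_1(C_w)=n_w$. We compute $\sum_wI_q(C_w)$ in two ways.

*First computation.* Let $\Delta\subset\Sigma\times\Sigma$ be the diagonal. We have
$$\sum_w\operatorname{cl}(C_w)=(\mathrm{pr}\times\mathrm{pr})^*\operatorname{cl}(\Delta),$$
because this holds where $\mathrm{pr}$ is étale. The construction $\theta_y\Gamma^*$ makes sense on $\Sigma$ too, and it commutes with $\mathrm{pr}^*$.

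In linear coordinates centred at $N$, the map $g$ is linear. The fraction defining $\operatorname{cl}(\Delta)$ then gives
$$\theta_y\Gamma^*\operatorname{cl}(\Delta)=\frac{\det(1-yg\mid\mathfrak h^{N^-})}{\det(1-g\mid\mathfrak h^{N^-})}\operatorname{cl}(\{N\}).$$
Also $\int\mathrm{pr}^*\operatorname{cl}(\{N\})=\deg\mathrm{pr}=|W|$. Hence
$$\sum_wI_q(C_w)=|W|\,\frac{\det(1-\operatorname{Ad}f\mid\mathfrak h^{N^-})}{\det(1-q^{-1}\operatorname{Ad}f\mid\mathfrak h^{N^-})}.\tag{5.2}$$

*Second computation.* Fix $w$. At $(z_1,z_2)\in\mathcal Y$, call an isomorphism $A:T_{z_2}\widetilde\Sigma\to T_{z_1}\widetilde\Sigma$ *admissible* if it covers $w$ on $\hat{\mathfrak t}$ and preserves $\beta$ on the kernels of $da$. To $A$ attach the line of $n$-forms obtained by pulling back the volume forms on $T_{z_1}\widetilde\Sigma$ along $(v_1,v_2)\mapsto v_1-Av_2$.

These lines span a subbundle $\mathcal P_w\subset\Omega^n_{\mathcal Y}$. Indeed, the tangent bundle of $\widetilde\Sigma$, together with $da$ and $\beta$, is locally trivial.

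At a general point of $C_w$, the tangent space is the graph of $d\mathrm{pr}_{z_1}^{-1}\circ d\mathrm{pr}_{z_2}$, which is admissible. So the numerator $de_1\wedge\dots\wedge de_n$ takes values in $\mathcal P_w$ along $C_w$. The image of $\operatorname{cl}(C_w)$ in $H^n_{C_w}(\mathcal Y,\Omega^n/\mathcal P_w)$ thus vanishes generically, and hence vanishes. Therefore $\operatorname{cl}(C_w)$ comes from $H^n_{C_w}(\mathcal Y,\mathcal P_w)$.

At $(z,gz)$, the map $\theta_y$ sends the form attached to $A$ to $\det(1-yA\,dg)$ times the volume form. By (5.1), $A\,dg$ induces $q^{-1}w\sigma$ on $\hat{\mathfrak t}$. On $\ker da$ it is a symplectic similitude with multiplier $q^{-1}$. Its eigenvalues there form $m$ pairs $\alpha,\alpha'$ with $\alpha\alpha'=q^{-1}$, and each pair satisfies
$$(1-q\alpha)(1-q\alpha')=q(1-\alpha)(1-\alpha').$$
Consequently, on the whole bundle $\Gamma^*\mathcal P_w$,
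$$\theta_q=q^m\frac{\det(1-w\sigma)}{\det(1-q^{-1}w\sigma)}\,\theta_1 .$$
So $I_q(C_w)$ is this scalar times $n_w$. Substituting in (5.2) proves the proposition. ∎

*Proof of Theorem 5.1.* For elliptic $w\sigma$ we have $|X/(1-w\sigma)X|=\det(1-w\sigma)$. For other $w$ this determinant is zero. By Proposition 3.2(2) and Lemma 5.2, $\dim\operatorname{res}_\varphi\delta$ is $\varepsilon q^\nu$ times the left side of Proposition 5.3.

The $L$-factor of $\operatorname{Ad}\circ\varphi$ is defined by the action of the geometric Frobenius $f^{-1}$ on $\mathfrak h^N$, which is dual to $\mathfrak h^{N^-}$. So
$$L(z,\operatorname{Ad}\circ\varphi)=\det(1-q^{-z}\operatorname{Ad}f\mid\mathfrak h^{N^-})^{-1}.$$
The Artin conductor is $\dim\hat{\mathfrak g}-\dim\mathfrak h^N=2(\nu-m)$, so the $\epsilon$-factor at $0$ has absolute value $q^{\nu-m}$. Since $\operatorname{Ad}\circ\varphi$ is self-dual,
$$\dim\operatorname{res}_\varphi\delta=\varepsilon\,q^{\nu-m}\frac{L(1,\operatorname{Ad}\circ\varphi)}{L(0,\operatorname{Ad}\circ\varphi)}=\pm|\gamma(0,\operatorname{Ad}\circ\varphi,\psi)|.$$
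The last equality uses that the left side is rational. This number is nonzero, by the description of the eigenvalues in §5.1. ∎

*Example.* Take $G=G_2$, $s=1$, $N$ subregular and $f=q^{h/2}$. Then $n_w$ is the trace of $w$ on the cohomology of the Springer fibre. With $x=q^{-1}$, Proposition 5.3 reads
$$\frac1{1+x+x^2}-\frac1{(1+x)^2}=\frac{x}{(1+x)^2(1+x+x^2)}.$$
Here $S_\varphi$ is the symmetric group of order $6$. Formula (1.2) gives the known values $\frac{\dim\rho}{6}\cdot\frac{q^9}{(q+1)^2(q^2+q+1)}$.

## 6. Proof of Theorem A

Let $\varphi$ be tame and discrete, lying over $\lambda$. Apply Proposition 3.2(3) with $U$ faithful. It shows that the character of $\operatorname{res}_\varphi\delta$ vanishes away from $1\in S_\varphi$.

For $\rho\in\operatorname{Irr}S_\varphi$, let $v_\rho\in\Lambda_\lambda$ be the vector with $\operatorname{res}_\varphi v_\rho=\rho$. By Theorems 4.1(2) and 5.1, it has norm one, and
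$$\operatorname{rk}v_\rho=\langle\operatorname{res}_\varphi\delta,\rho\rangle=\pm\frac{\dim\rho}{|S_\varphi|}\,|\gamma(0,\operatorname{Ad}\circ\varphi,\psi)|\neq0 .$$
Under the isometry of Lemma 3.1, a vector of norm one lies in a single $\Lambda(G_b)$. By Lemma 2.1, exactly one of $\pm v_\rho$ is the class of a depth-zero discrete series $\pi_{\varphi,\rho}$ of $G_b(F)$. Its formal degree is given by (1.2). By (Z2), $Z(\hat G)^\sigma$ acts on $\rho$ through $b$. Distinct pairs $(\varphi,\rho)$ give orthogonal vectors, and hence distinct representations.

Conversely, let $\pi$ be a depth-zero discrete series of some $G_b(F)$. Then $\mathfrak A_\pi$ lies in a single $\mathcal C^\lambda$, and $\operatorname{rk}\pi\neq0$. By Theorem 4.1, a unique discrete $\varphi$ lies over $\lambda$, and $\operatorname{res}_\varphi\mathfrak A_\pi$ has norm one in $R(S_\varphi)$. It is therefore $\pm\rho$ for an irreducible $\rho$, and $\pi=\pi_{\varphi,\rho}$. This proves surjectivity and the stated characterisation. ∎

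## 7. Proof of Theorem B

Assume that $p$ is odd and $p\nmid|W|$. Let $\vartheta$ be the restriction of an $L$-parameter to wild inertia. Its centraliser is a Levi subgroup $\hat G^0\subset\hat G$ with an outer action of $W_F$, dual to a quasi-split group $G^0$. We use the following from [DF, §1, "Main result (Take 2)" and the discussion after it].

- The category of smooth representations of $G_b(F)$ is a product of subcategories $\operatorname{Rep}^{\vartheta,I}$. Here $I$ runs over the $G_b(F)$-classes of rational embeddings of the connected centre of $G^0$ into $G_b$, within a geometric class determined by $\vartheta$. The centraliser $G_I^0$ of such an embedding is an inner form of $G^0$.
- There is an equivalence $\mathcal I$ from the depth-zero representations of $G^0_I(F)$ to $\operatorname{Rep}^{\vartheta,I}$. For $\tau$ trivial on $G_I^0(F)_{x,0+}$, it sends $\operatorname{ind}_{G_I^0(F)_x}\tau$ to $\operatorname{ind}_{K_x}(\kappa_x\otimes\tau)$.
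- Here $K_x$ and $\kappa_x$ are Yu's group and twisted Heisenberg–Weil representation. They are attached to the sequence $G^0_I\subset G^1\subset\dots\subset G^d=G_b$ dual to the centralisers of $\vartheta$ on the upper ramification groups, with jumps $r_0<\dots<r_{d-1}$.
- Some extension of $\vartheta$ to $W_F$ preserves a pinning of $\hat G^0$. The resulting $L$-embedding identifies the tame parameters $\varphi^0$ of $G^0$ with the parameters $\varphi$ of $G$ that extend $\vartheta$. Clearly $S_\varphi=S_{\varphi^0}$.

**The index sets.** The group $G^0$ is unramified exactly when $\varphi(I_F)$ acts on $\hat G^0$ by inner automorphisms, that is, when $\varphi(I_F)\subset\hat G^0$. The image of $\vartheta$ is central in $\hat G^0$, and tame inertia is procyclic. So this condition says that $\varphi(I_F)$ lies in a torus. Assume that it holds.

If the centre of $G^0$ is isotropic, no such $\varphi$ is discrete. In that case the Euler pairing on $\operatorname{Rep}^{\vartheta,I}$ vanishes, by the argument of Lemma 3.1(2), so there are no discrete series either. We may thus assume that $G^0$ has anisotropic centre.

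By Lang's theorem, $G^0$ occurs as a twisted Levi subgroup of a reductive integral model of $G$. The geometric class of embeddings is then the homogeneous space $G/G^0$. Hence the pairs $(b,I)$ are indexed by $H^1(F,G^0)$. The element $b$ is the image in $H^1(F,G)$, and $G^0_I$ is the corresponding pure inner form.

**Comparison of ranks.** This is the index computation underlying [Sc]. Put
$$D_i=\dim G^{i+1}-\dim G^i,\qquad n_i(t)=\dim_{\mathbb F_q}(\mathfrak g^{i+1}/\mathfrak g^i)_{x,t:t+}.$$
The function $n_i$ is even and $1$-periodic, and its values on $[0,1)$ sum to $D_i$. The $r_i$ are integers by the Hasse–Arf theorem, because $\varphi(I_F)$ is abelian.

By the definitions of $K_x$ and $\kappa_x$, and by (1.1), the functor $\mathcal I$ multiplies the rank of $\operatorname{ind}_{G^0_I(F)_x}\tau$ by $q^e$, where
$$e=\sum_i\Bigl(\frac{D_i+n_i(0)}2+\sum_{0<t<r_i/2}n_i(t)+\frac{n_i(r_i/2)}2\Bigr)=\frac12\sum_iD_i(1+r_i).$$
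The first term is the ratio of the volumes (1.1). The second is the index of $K_x\cap G_b(F)_{x,0+}$ in $G_b(F)_{x,0+}$. The third is the dimension of $\kappa_x$. The last equality uses $n_i(t)=n_i(r_i-t)$.

Every depth-zero representation of finite length has a finite resolution by such induced representations. So $\operatorname{rk}\circ\,\mathcal I=q^e\operatorname{rk}$. The equivalence $\mathcal I$ also preserves $\mathrm{EP}$. By Lemma 2.1, the induced isometry of lattices gives a bijection on discrete series that multiplies formal degrees by $q^e$.

**Comparison of $\gamma$-factors.** The representation $\hat{\mathfrak g}/\hat{\mathfrak g}^0$ has no invariants under wild inertia. So its $L$-factor is $1$, and its Artin conductor is $\sum_iD_i(1+r_i)=2e$. Therefore
$$|\gamma(0,\operatorname{Ad}\circ\varphi,\psi)|=q^e\,|\gamma(0,\operatorname{Ad}\circ\varphi^0,\psi)|.$$
Theorem B now follows from Theorem A applied to the groups $G^0$. ∎

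## References

- [BCHN] D. Ben-Zvi, H. Chen, D. Helm, D. Nadler, *Between coherent and constructible local Langlands correspondences*, arXiv:2302.00039.
- [Be] R. Bezrukavnikov, *On two geometric realizations of an affine Hecke algebra*, Publ. Math. IHÉS 123 (2016).
- [BK] A. Bertoloni Meli, T. Koshikawa, *Cuspidal sheaves on the stack of L-parameters*, arXiv:2611.00220.
- [BP] R. Beuzart-Plessis, *The Hiraga–Ichino–Ikeda conjecture on formal degrees for classical groups*, preprint (2025).
- [CO1] D. Ciubotaru, E. Opdam, *Formal degrees of unipotent discrete series representations and the exotic Fourier transform*, arXiv:1310.3546.
- [CO2] D. Ciubotaru, E. Opdam, *A uniform classification of discrete series representations of affine Hecke algebras*, Algebra Number Theory 11 (2017).
- [CR] A. Chatzistamatiou, K. Rülling, *Higher direct images of the structure sheaf in positive characteristic*, Algebra Number Theory 5 (2011).
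- [DF] J.-F. Dat, J. Fintzen, *Parametrization and reduction to depth zero of $\overline{\mathbb Z}[1/p]$-blocks of tame $p$-adic groups*, arXiv:2602.12333.
- [DL] P. Deligne, G. Lusztig, *Representations of reductive groups over finite fields*, Ann. of Math. 103 (1976).
- [DR] S. DeBacker, M. Reeder, *Depth-zero supercuspidal L-packets and their stability*, Ann. of Math. 169 (2009).
- [Fj] A. Fujii, *Parametrization of supercuspidal representations of depth zero for some simple adjoint groups*, arXiv:2504.17225.
- [FOS] Y. Feng, E. Opdam, M. Solleveld, *On formal degrees of unipotent representations*, arXiv:1910.07198.
- [Fu] W. Fulton, *Intersection Theory*, 2nd ed., Springer, 1998.
- [Gi] V. Ginzburg, *Harish-Chandra bimodules for quantized Slodowy slices*, Represent. Theory 13 (2009).
- [Gr] B. Gross, *On the motive of a reductive group*, Invent. Math. 130 (1997).
- [HII] K. Hiraga, A. Ichino, T. Ikeda, *Formal degrees and adjoint $\gamma$-factors*, J. Amer. Math. Soc. 21 (2008), and its correction.
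- [HKW] D. Hansen, T. Kaletha, J. Weinstein, *On the Kottwitz conjecture for local shtuka spaces*, Forum Math. Pi 10 (2022).
- [Ka] T. Kaletha, *Supercuspidal L-packets*, arXiv:1912.03274.
- [Lu] G. Lusztig, *Classification of unipotent representations of simple $p$-adic groups*, I, IMRN (1995); II, Represent. Theory 6 (2002).
- [Me] R. Meyer, *Homological algebra for Schwartz algebras of reductive $p$-adic groups*, in *Noncommutative Geometry and Number Theory*, Vieweg, 2006.
- [Mi1] M. Mishra, *Local Langlands correspondence for tame supercuspidal representations*, arXiv:2605.05201.
- [Mi2] M. Mishra, *Comparing $p$-adic representations and Langlands parameters by reduction to depth zero*, arXiv:2611.40645.
- [MS] R. Meyer, M. Solleveld, *Resolutions for representations of reductive $p$-adic groups via their buildings*, J. reine angew. Math. 647 (2010).
- [Oh] K. Ohara, *On the formal degree conjecture for non-singular supercuspidal representations*, IMRN (2023).
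- [OS] E. Opdam, M. Solleveld, *Extensions of tempered representations*, Geom. Funct. Anal. 23 (2013).
- [Re] M. Reeder, *Formal degrees and L-packets of unipotent discrete series representations of exceptional $p$-adic groups*, J. reine angew. Math. 520 (2000).
- [Ri] G. Ricci, *Formal degree of principal series of quasi-split groups*, arXiv:2604.14823.
- [Sc] D. Schwein, *Formal degree of regular supercuspidals*, J. Eur. Math. Soc. 26 (2024).
- [Sl] P. Slodowy, *Simple Singularities and Simple Algebraic Groups*, Lecture Notes in Math. 815, Springer, 1980.
- [SS] P. Schneider, U. Stuhler, *Representation theory and sheaves on the Bruhat–Tits building*, Publ. Math. IHÉS 85 (1997).
- [SX] M. Solleveld, Y. Xu, *Hecke algebras and local Langlands correspondence for non-singular depth-zero representations*, arXiv:2411.19846.
- [Ta] J. Tate, *Homology of Noetherian rings and local rings*, Illinois J. Math. 1 (1957).
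- [Tk] Y. Takanashi, *On the Hiraga–Ichino–Ikeda conjecture on formal degrees for $\mathrm G_2$*, arXiv:2609.19430.
- [Z] X. Zhu, *Tame categorical local Langlands correspondence*, arXiv:2504.07482.
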